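\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\PK}{(\mathcal{P}_{K,\varrho})}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lift}{Lift}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{maintheorem}{Theorem}
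\newtheorem{assumption}{Assumption}
\newtheorem*{informal}{Informal main results}
\newtheorem*{properties}{Properties $\PK$}

\title{Learning Gaussian location mixtures in polynomial time:\\ a localized diffusion approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every mixture of $k$ Gaussians with identity covariance in $\R^d$ can be learned to total variation error $\varepsilon$ in time polynomial in $d$, $k$ and $1/\varepsilon$. Nothing is assumed on the weights, the separation or the diameter of the means. Earlier algorithms either took quasi-polynomial time or required all the means to lie in a ball of radius $O(\sqrt{\log k})$. The result extends to mixing measures carried by sets of bounded box dimension. The method also gives polynomial-time score estimation, and polynomial-time clustering at the optimal separation $\sqrt{\log k}$ with no upper bound on the distances between means. The proof lowers the noise of a diffusion dyadically, and uses only local regularity of the noised law at each level.
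\end{abstract}

\section{Overview}

\subsection{Learning Gaussian mixtures}

Let $\gamma$ be the standard Gaussian density on $\R^d$. We observe independent copies of $X=\mu+Z$, where $Z\sim\gamma$ and the \emph{latent mean} $\mu$ is drawn independently from an unknown \emph{mixing measure} $\pi$. The goal is to learn the density $p^\star:=\pi*\gamma$ well enough to generate new data from it.

When $\pi$ has $k$ atoms, $kd/\varepsilon^2$ observations suffice for error $\varepsilon$ in total variation, up to logarithms \citep{ashtiani}. The estimators attaining this bound take exponential time. Whether time $\mathrm{poly}(d,k,1/\varepsilon)$ is achievable for all such mixtures is a basic question of computational learning theory, which to our knowledge has remained open. We answer it positively, starting from two elementary operations on the data.

\subsubsection{Forward process and Brownian lift}

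Fix a \emph{center} $c\in\R^d$ and a \emph{noise level} $\sigma\ge1$. Running the Ornstein--Uhlenbeck process from $X-c$ for a time $\log\sigma$ produces
\begin{equation}\label{eq:forward}
\frac{X-c}{\sigma}+\sqrt{1-\sigma^{-2}}\,Z_1 ,
\end{equation}
where $Z_1\sim\gamma$ is independent of the data. Given $\mu$, this vector has law $\mathcal N(\theta,I)$ with $\theta:=(\mu-c)/\sigma$.

As in diffusion models, we view a point as the end of a trajectory. For an integer $T\ge1$, a \emph{path} is a sequence of increments $y=(y_1,\dots,y_T)\in(\R^d)^T$, with endpoint $S(y):=T^{-1/2}\sum_t y_t$. Let $P_\theta$ be the density of $\mathcal N(\theta/\sqrt T,I)^{\otimes T}$, which describes a discretized Brownian motion with drift $\theta$. Let $\E_\theta$ be the associated expectation. We have
\begin{equation}\label{eq:lr}
\ell_\theta:=\frac{P_\theta}{P_0}=e^{\langle\theta,S\rangle-\|\theta\|^2/2},
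\qquad
\sqrt{\ell_\theta}=e^{-\|\theta\|^2/8}\,\ell_{\theta/2},
\qquad
\E_0[\ell_{\theta/2}^4]=e^{3\|\theta\|^2/2}.
\end{equation}
A point $x$ is turned into a path with endpoint $x$ by drawing $\omega\sim P_0$ and setting
\[
\Lift(x,\omega)_t:=\omega_t+\frac{x-S(\omega)}{\sqrt T}.
\]
Under $P_0$, the endpoint $S(\omega)\sim\gamma$ is independent of the bridge $(\omega_t-S(\omega)/\sqrt T)_t$. Hence the lift of a vector with law $\mathcal N(\theta,I)$ has density $P_\theta$.

\subsubsection{Splitting an observation in two}

Since the noise covariance is known, one observation gives two independent views of its latent mean. This classical device is also called data fission \citep{leiner}.

\begin{lemma}[Splitting]\label{lem:split}
From $X$, $c$ and $\sigma\ge 1$, one can generate two paths $Y^+,Y^-$ which, given $\mu$, are independent with density $P_{\theta/2}$, where $\theta=(\mu-c)/\sigma$.
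\end{lemma}

\begin{proof}
With independent $Z_1,Z_2\sim\gamma$, form the two vectors
$\frac{X-c}{2\sigma}+\big(\frac12-\frac1{4\sigma^2}\big)^{1/2}Z_1\pm\frac{Z_2}{\sqrt2}$.
Given $\mu$, they are jointly Gaussian and uncorrelated, each with law $\mathcal N(\theta/2,I)$. Lift them independently.
\end{proof}

\subsection{Running times for mixture learning}

\subsubsection{Prior works}

The literature studies two tasks, according to whether the components are assumed to be separated.

\begin{itemize}[leftmargin=*]
\item For density estimation, without separation:
\begin{itemize}[leftmargin=*]
\item \citet{moitra} and \citet{suresh} give algorithms which are polynomial for fixed $k$ and at least exponential in $k$.
\item \citet{dk20} reach the quasi-polynomial time $\mathrm{poly}(d)\,(k/\varepsilon)^{O(\log^2k)}$.
\item \citet{gkl} obtain quasi-polynomial time with a diffusion model, under a minimum weight assumption. Their result covers mixing measures supported on $k$ balls of constant radius, and thus on low-dimensional manifolds. See also \citet{cks}, and the survey of \citet{survey}.
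\item \citet{dk24} achieve time $\mathrm{poly}(d,k,1/\varepsilon)$ when all the means lie in a ball of radius $O(\sqrt{\log k})$. This is the result closest to ours.
\end{itemize}
\item For clustering, with weights at least $1/\mathrm{poly}(k)$ and means at mutual distance at least $\Delta$:
\begin{itemize}[leftmargin=*]
\item After \citet{dasgupta}, polynomial time was obtained for $\Delta$ about $k^{1/4}$ \citep{vw}, and then for $\Delta=k^a$ with any fixed $a>0$ \citep{hl,kss,dks18}.
\item \citet{rv} show that polynomially many observations determine the means when $\Delta\ge C\sqrt{\log k}$, and do not when $\Delta=o(\sqrt{\log k})$. They leave open the existence of an efficient algorithm at this threshold.
\item \citet{ll} give one for $\Delta=(\log k)^{1/2+a}$. \citet{dk24} reach $\Delta=C\sqrt{\log k}$ when the largest distance between means is comparable to the smallest.
\end{itemize}
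\end{itemize}

Some restriction on the covariances appears to be necessary. For arbitrary covariances, there are super-polynomial statistical query lower bounds \citep{dks17} and cryptographic hardness results \citep{bruna}.

\subsubsection{Main contribution}

\begin{informal}
Let $p^\star=\pi*\gamma$ on $\R^d$.
\begin{itemize}[leftmargin=*]
\item \emph{(Density estimation, Theorem~\ref{thm:density})} If $\pi$ has at most $k$ atoms, one can compute in time $\mathrm{poly}(d,k,1/\varepsilon)$ both a sampler and an explicit density estimate with expected $L^1$ error at most $\varepsilon$. If $\supp\pi$ is only covered by $k\tau^{-m}$ balls of radius $\tau$ for all $\tau\le1$, the time is multiplied by $(d+1)^{O(m)}$.
\item \emph{(Score estimation, Corollary~\ref{cor:score})} The score at any given time of the forward process can be learned in $L^2$ within a bound of the same form.
\item \emph{(Clustering, Theorem~\ref{thm:cluster})} If $\pi$ has $k$ atoms with weights at least $w$ and mutual distances at least $C\sqrt{\log(k/(w\varepsilon))}$, its atoms and weights can be recovered to accuracy $\varepsilon$ in time $\mathrm{poly}(d,k,1/w,1/\varepsilon)$.
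\end{itemize}
\end{informal}

\subsubsection{Comments}

\paragraph{Related methods}
The proof shares its use of local regularity, one noise level at a time, with the minimax analysis of score-based models by \citet{sal}. These authors observe that the noised law inherits regularity from the model, and that this regularity is needed only on localized sets, one dyadic range of noise at a time. Outside these sets a cut-off suffices. A generic stability bound and an oracle inequality then conclude. Their dimension is fixed and their optimization is idealized, so we cannot invoke their theorems. Their steps have loose counterparts here, whose cost is polynomial in $d$.

Several ideas are borrowed. Compressing a high-order tensor one factor at a time is due to \citet{ll} and was developed by \citet{dk24}. Using a denoiser at one noise level to get centers for the next is due to \citet{gkl}. The low rank of cross-moments between independent views is standard \citep{ahk}. Squared tensor trains and their sequential sampling come from physics \citep{fv,han}.

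\paragraph{Strength of the result}
The obstacle to localization is that distant components cannot be cleanly discarded. A test accepts a component at distance $s$ from the center with probability about $e^{-c_0s^2}$, while local moment estimators amplify it by $e^{C_0s^2}$ with $C_0>c_0$. Three observations avoid this conflict.

\begin{itemize}[leftmargin=*]
\item \textbf{Cut-offs preserve rank.} If each of the two views is truncated separately, their cross-moment stays positive semidefinite with rank at most $k$. Distant components then do no harm, and need not be removed (Proposition~\ref{prop:filter}).
\item \textbf{A subspace gives a denoiser.} We learn a $k$-dimensional space which nearly contains the \emph{square roots} of the nearby likelihoods. This space defines a diffusion whose drift locates these components within $O(\sigma\sqrt{\log k})$. The bound does not involve the previous localization radius, so errors do not build up across noise levels (Proposition~\ref{prop:drift}).
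\item \textbf{The final fit is convex.} The same spaces define a convex class of probability densities. A likelihood fit over this class tolerates the light components that were missed (Proposition~\ref{prop:oracle}).
\end{itemize}

\paragraph{Limits of the result}
\begin{itemize}[leftmargin=*]
\item \textbf{Model.} The components share a known covariance, taken to be the identity after whitening. Our extension to continuous $\pi$ needs bounded box dimension to be polynomial, so it does not cover full-dimensional balls as \citet{gkl} do.
\item \textbf{Improper output.} The estimated density is not itself a mixture of $k$ Gaussians.
\item \textbf{Exponents.} They are absolute constants, but they are large.
\end{itemize}

\subsection{Organisation of the paper}

Section~\ref{sec:framework} sets up the model and isolates the two properties that we use. Section~\ref{sec:generic} introduces the class of estimators, with a stability bound and an oracle inequality. Section~\ref{sec:learning} builds the algorithm and proves its guarantee. The final theorems are in Section~\ref{sec:final}, and the remaining proofs are in the appendices.

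\section{Statistical framework}\label{sec:framework}

\subsection{General notation}

We write $\|\cdot\|$ for the Euclidean norm and $\B(c,r)$ for the closed ball. The norms of $L^1$ and $L^2$ for Lebesgue measure are $\|\cdot\|_1$ and $\|\cdot\|_2$. Matrices carry the inner product $\langle A,A'\rangle=\tr(A^\top A')$ and its norm $\|\cdot\|_F$. The eigenvalues of a symmetric matrix are $\lambda_1\ge\lambda_2\ge\cdots$. The letter $C$ denotes absolute constants, not always the same.

The \emph{cost} of an algorithm is the number of observations that it reads plus the number of operations that it performs. We work with real arithmetic. Comparisons, arithmetic operations, $\exp$, $\log$, square roots, and draws of uniform or Gaussian variables cost one unit. Diagonalizing a symmetric $D\times D$ matrix costs $D^3$ units. Observations are called \emph{fresh} if they have not been used before.

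\subsection{Model setup}

Let $k\ge2$ be an integer and let $m\ge0$.

\begin{assumption}\label{ass}
For every $\tau\in(0,1]$, the support of $\pi$ is covered by at most $k\tau^{-m}$ balls of radius $\tau$.
\end{assumption}

We write $\mathcal A_{k,m}$ for the class of such probability measures on $\R^d$. Thus $\mathcal A_{k,0}$ is exactly the class of measures with at most $k$ atoms. For an integer $m\ge1$, any measure carried by $k_0$ images of $[0,1]^m$ under $R$-Lipschitz maps belongs to $\mathcal A_{k,m}$ with $k=k_0\lceil 1+R\sqrt m\rceil^m$. The model puts no bound on the diameter of the support.

\subsection{Model properties}

The analysis uses Assumption~\ref{ass} only through the following two properties, where $K\ge2$ is an integer and $\varrho\ge0$.

\begin{properties}
\leavevmode
\begin{enumerate}[leftmargin=*]
\item The support of $\pi$ has a Borel partition into at most $K$ \emph{cells} of diameter at most $2$.
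\item There is a linear space $\mathcal E\subset L^1(\R^d)$ of dimension at most $K$ such that, for every $\mu\in\supp\pi$, the density $\gamma(\cdot-\mu)$ is within $L^1$ distance $\varrho$ of $\mathcal E$.
\end{enumerate}
\end{properties}

The algorithm knows neither the cells nor $\mathcal E$. The second property is the regularity that Gaussian smoothing creates, however rough $\pi$ is.

\begin{lemma}[$\pi\in\mathcal A_{k,m}\Rightarrow\PK$]\label{lem:model}
Let $\pi\in\mathcal A_{k,m}$ and $a\ge1$. For every integer $K\ge k^2(d+1)^{4(a+1)m}$, Properties $\PK$ hold with $\varrho=K^{-a}$. If $m=0$, they also hold with $K=k$, $\varrho=0$ and single points as cells.
\end{lemma}

Appendix~\ref{app:model} contains the proof.

\section{A generic two-step analysis of squared linear filters}\label{sec:generic}

Nothing in this section depends on the model for $\pi$. After defining the estimators, we show how to extract from them a denoiser (Section~\ref{sec:drift}) and a density estimate (Section~\ref{sec:oracle}).

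\subsection{Forward filters and backward samplers}

\begin{definition}[Filter]\label{def:filter}
Set $k_0:=1$ and $k_t:=\min\{K,(d+1)k_{t-1}\}$. A \emph{filter} of width $K$ and length $T$ is a sequence $U=(U_1,\dots,U_T)$ of matrices $U_t\in\R^{k_t\times(d+1)k_{t-1}}$ with $U_tU_t^\top=I$. Its \emph{features} are the functions of the path given by
\[
\phi_0:=1,\qquad \psi_t:=\phi_{t-1}\otimes(1,y_t),\qquad \phi_t:=U_t\psi_t .
\]
\end{definition}

Under $P_0$, the vector $(1,y_t)\in\R^{d+1}$ has identity second moment and is independent of $\phi_{t-1}$. By induction,
\begin{equation}\label{eq:ortho}
\E_0[\psi_t\psi_t^\top]=I,\qquad \E_0[\phi_t\phi_t^\top]=I .
\end{equation}
Let $\res_U(\theta)$ be the distance in $L^2(P_0)$ from the unit vector $\sqrt{\ell_\theta}$ to the span of the coordinates of $\phi_T$. By \eqref{eq:lr} and \eqref{eq:ortho},
\begin{equation}\label{eq:res}
\res_U(\theta)^2=1-\big\|\E_0[\sqrt{\ell_\theta}\,\phi_T]\big\|^2
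=1-e^{-\|\theta\|^2/4}\,\big\|\E_{\theta/2}[\phi_T]\big\|^2 .
\end{equation}
The last expression involves $P_{\theta/2}$, which is the law supplied by Lemma~\ref{lem:split}.

For a $k_T\times k_T$ matrix $A\succeq0$ with $\tr A=1$, the function
\[
Q_{U,A}:=(\phi_T^\top A\,\phi_T)\,P_0
\]
is a probability density on paths. It can be generated backward in time.

\begin{lemma}[Backward sampler]\label{lem:backward}
Almost everywhere,
\[
Q_{U,A}(y)=\prod_{t=1}^Tq_t(y_t),\qquad q_t(z)=(1,z)^\top G_t\,(1,z)\,\gamma(z),
\]
where $G_t\succeq0$ has trace one and depends only on $U$, $A$ and $y_{t+1},\dots,y_T$. Each $q_t$ is a probability density, and $\int\langle v,z\rangle^2q_t(z)\dd z\le3$ for every unit vector $v$. The \emph{drifts}
\[
u_t:=\sqrt T\int z\,q_t(z)\,\dd z
\]
can be computed along a given path at cost $(KdT)^C$, and $Q_{U,A}$ can be sampled exactly at expected cost $(KdT)^C$.
\end{lemma}

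The proof is in Appendix~\ref{app:backward}. For a mixture of the laws $P_\theta$, the drift defined in the same way is the posterior mean of $\theta$ given the increments already generated. By Tweedie's formula, this is the score up to an affine transformation. So $u_t$ plays the role of an estimated score.

\subsection{Quantitative stability of the drift}\label{sec:drift}

Analyses of diffusion models bound a distance between laws by a time-integrated drift error. We need the converse, under the weak hypothesis that one law dominates the other up to a factor of order $K$.

\begin{proposition}[A filter is a denoiser]\label{prop:drift}
Let $U$ be a filter of width $K$ and length $T$. Let $u_t$ be the drifts of $Q_{U,A}$ for $A=I/k_T$, and set $\bar u:=\frac1T\sum_tu_t$. Suppose that $\|\theta\|^2\le T$ and $\res_U(\theta)\le1/4$. Then, with probability at least $1/2$ under $P_\theta$,
\[
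\|\bar u-\theta\|^2\le\frac1T\sum_{t=1}^T\|u_t-\theta\|^2\le10\log(64K).
\]
\end{proposition}

We prove this in Appendix~\ref{app:drift}. The right-hand side depends on neither $d$ nor $\|\theta\|$. No condition is imposed on the other directions spanned by the features, which may be arbitrary.

\subsection{Quantitative oracle bound for the convex fit}\label{sec:oracle}

Let $\cC\subset\R^d$ be a finite set, and for each $c\in\cC$ let $U^c$ be a filter of width $K$ and length $T$, with final features $\phi_T^c$. Define
\[
f^c(y):=\sqrt{P_c(y)}\;\phi^c_T\big(y_1-c/\sqrt T,\dots,y_T-c/\sqrt T\big).
\]
The coordinates of $f^c$ are orthonormal in $L^2(\dd y)$. By translation, the distance from $\sqrt{P_\mu}$ to their span is $\res_{U^c}(\mu-c)$.

Let $F(y)$ be the block-diagonal matrix with blocks $f^c(y)f^c(y)^\top$, and let $M\le K|\cC|$ be its size. Let $\cK$ be the convex set of positive semidefinite matrices of trace one with the same block structure. For $A\in\cK$, put
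\[
Q_A(y):=\langle A,F(y)\rangle .
\]
This is a mixture of translates of the densities of Lemma~\ref{lem:backward}, with weights the traces of the blocks of $A$. Hence it can be evaluated and sampled efficiently.

\begin{proposition}[Oracle inequality]\label{prop:oracle}
Let $\alpha\in(0,1/2]$ and let $P$ be any probability density on paths. From $\lceil M^2/\alpha^4\rceil$ independent paths with density $P$, one can compute at cost $(K|\cC|dT/\alpha)^C$ a matrix $\widehat A\in\cK$ such that
\[
\E\|Q_{\widehat A}-P\|_1\le2\sqrt\alpha+2\inf_{A\in\cK}\big\|\sqrt P-\sqrt{Q_A}\big\|_2 .
\]
\end{proposition}

The proof, in Appendix~\ref{app:oracle}, applies online gradient ascent \citep{zinkevich} to the log-likelihood. The robustness of likelihood methods on convex models is a known phenomenon \citep{bb}.

\section{From local regularity to guarantees for density estimation}\label{sec:learning}

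The lift of an observation has density $P^\star:=\int P_\mu\,\pi(\dd\mu)$. This section shows that Properties $\PK$ suffice to learn $P^\star$.

\begin{lemma}[Properties $\PK$ imply efficient learning]\label{lem:main}
There are an absolute constant $C_1\ge1$ and an algorithm with inputs $K\ge2$ and $\varepsilon\in(0,1)$, of cost at most $(Kd/\varepsilon)^{C_1}$, with the following guarantee. It returns a length $T$, centers $\cC$, filters $(U^c)_{c\in\cC}$ and a matrix $\widehat A\in\cK$. If $\pi$ satisfies $\PK$ with $\varrho\le(Kd/\varepsilon)^{-C_1}$, then
\[
\E\|Q_{\widehat A}-P^\star\|_1\le\varepsilon .
\]
\end{lemma}

\subsection{Learning a filter around a given center}

We first learn a filter adapted to the latent means near a given center. The rest of $\pi$ may lie anywhere.

\begin{proposition}[Local approximation]\label{prop:filter}
Let $c\in\R^d$, $\sigma\ge1$, $r\ge1$, $\eta\in(0,1)$, and put $N:=Kde^{r^2}/\eta$. At cost $N^C$, one can compute a filter $U$ of width $K$ and length $T=\lceil r^4/\eta\rceil$ such that, if $\pi$ satisfies $\PK$ with $\varrho\le N^{-C}$,
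\[
\E\int_{\B(c,r\sigma)}\res_U\Big(\frac{\mu-c}{\sigma}\Big)^2\pi(\dd\mu)\le\eta .
\]
\end{proposition}

The construction is as follows. Set
\begin{equation}\label{eq:params}
D:=K(d+1),\qquad V:=\frac{8TD^{3/2}e^{r^2}}{\eta},\qquad n:=\Big\lceil\Big(\frac{16TDV^2}{\eta}\Big)^2\Big\rceil .
\end{equation}
Suppose that $U_1,\dots,U_{t-1}$ have been chosen, so that $\psi_t$ is known. Define its cut-off
\[
\chi_t:=\psi_t\,\one\{\|\psi_t\|\le V\}.
\]
Split $n$ fresh observations into pairs $(Y_l^+,Y_l^-)$ by Lemma~\ref{lem:split}, and form
\begin{equation}\label{eq:gammahat}
\widehat\Gamma_t:=\frac1{2n}\sum_{l=1}^n\Big(\chi_t(Y_l^+)\chi_t(Y_l^-)^\top+\chi_t(Y_l^-)\chi_t(Y_l^+)^\top\Big).
\end{equation}
The rows of $U_t$ are orthonormal eigenvectors for the $k_t$ largest eigenvalues of $\widehat\Gamma_t$. Appendix~\ref{app:filter} analyzes this construction.

\subsection{Locating the centers by dyadic noise reduction}

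Proposition~\ref{prop:filter} has polynomial cost when $r^2$ is logarithmic. At a high noise level, the observations themselves are centers of this quality. Proposition~\ref{prop:drift} then lets us halve the noise level repeatedly.

\begin{proposition}[Localization]\label{prop:centers}
Let $w,\delta\in(0,1)$, and put
\[
L:=\log\frac{64K}{w\delta},\qquad r:=15\sqrt L,\qquad N:=\frac{Kd}{w\delta}.
\]
At cost $N^C$, one can compute a set $\cC$ of at most $\lceil4L/w\rceil$ points with the following guarantee. If $\pi$ satisfies $\PK$ with $\varrho\le N^{-C}$, then with probability at least $1-\delta$, every cell of $\pi$-mass at least $w$ is contained in $\B(c,r)$ for some $c\in\cC$.
\end{proposition}

Let $J:=\lceil\log_2d\rceil$ and $n_j:=\lceil4(L+j)/w\rceil$. Take for $\cC_J$ a set of $n_J$ observations. For $j=J,\dots,1$, pass from $\cC_j$ to $\cC_{j-1}$ as follows, with $\sigma=2^j$.
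\begin{enumerate}[leftmargin=*]
\item \textbf{Fit.} For each $c\in\cC_j$, compute a filter $U^c$ by Proposition~\ref{prop:filter}, with radius $r$ and $\eta=\eta_j:=w\delta2^{-j-6}/n_j$.
\item \textbf{Denoise.} Draw $n_j$ fresh observations. For each of them and each $c\in\cC_j$, lift the vector \eqref{eq:forward} and compute the mean drift $\bar u$ of $U^c$ along the resulting path. Put $c+\sigma\bar u$ in a set $\mathcal D_j$ of candidates.
\item \textbf{Prune.} Draw $n_{j-1}$ fresh observations. For each of them, keep a nearest point of $\mathcal D_j$. These points form $\cC_{j-1}$.
\end{enumerate}
The output is $\cC:=\cC_0$. The pruning step keeps the number of centers from growing geometrically. The proof of Proposition~\ref{prop:centers} is in Appendix~\ref{app:centers}.

\subsection{Density estimation from local filters}

It remains to assemble the three ingredients. We locate the centers, learn one filter around each, and fit a matrix $A$ by the oracle inequality.

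\begin{proof}[Proof of Lemma~\ref{lem:main}]
\textbf{Centers and filters.}
Apply Proposition~\ref{prop:centers} with $w:=\varepsilon^2/(100K)$ and $\delta:=\varepsilon^2/100$. It gives a set $\cC$ of at most $n_0=\lceil4L/w\rceil$ centers. For each $c\in\cC$, apply Proposition~\ref{prop:filter} to fresh observations, with $\sigma=1$, $r=15\sqrt L$ and $\eta:=\varepsilon^2/(100n_0)$. All these filters have the same length $T$. Since
\[
e^{r^2}=\Big(\frac{64K}{w\delta}\Big)^{225}\le(K/\varepsilon)^C,
\]
the total cost is $(Kd/\varepsilon)^C$, and the conditions on $\varrho$ hold if $C_1$ is large enough.

\textbf{Approximation error.}
Let $\Omega:=\bigcup_{c\in\cC}\B(c,r)$. The cells of mass less than $w$ have total mass at most $Kw$, so $\E\,\pi(\Omega^{\mathrm c})\le Kw+\delta$. For each $\mu$, let $c(\mu)$ be a nearest center, with ties broken in a fixed order. Let $b_\mu$ be the unit vector in the direction of $\int\sqrt{P_\mu}\,f^{c(\mu)}$, or a fixed unit vector if this integral vanishes. By orthonormality,
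\[
\int\sqrt{P_\mu}\,\big|\langle b_\mu,f^{c(\mu)}\rangle\big|
\ge\Big(1-\res_{U^{c(\mu)}}(\mu-c(\mu))^2\Big)^{1/2}
\ge1-\res_{U^{c(\mu)}}(\mu-c(\mu))^2 .
\]
Place $b_\mu b_\mu^\top$ in the block $c(\mu)$ and integrate against $\pi$. This defines $A^\star\in\cK$, with $Q_{A^\star}=\int\langle b_\mu,f^{c(\mu)}\rangle^2\pi(\dd\mu)$. The Cauchy--Schwarz inequality in $L^2(\pi)$ gives, at every path,
\[
\sqrt{P^\star Q_{A^\star}}\ge\int\sqrt{P_\mu}\,\big|\langle b_\mu,f^{c(\mu)}\rangle\big|\,\pi(\dd\mu).
\]
Integrating over paths, we find
\[
\frac12\big\|\sqrt{P^\star}-\sqrt{Q_{A^\star}}\big\|_2^2
=1-\int\sqrt{P^\star Q_{A^\star}}
\le\pi(\Omega^{\mathrm c})+\sum_{c\in\cC}\int_{\B(c,r)}\res_{U^c}(\mu-c)^2\,\pi(\dd\mu).
\]
The expectation of the right-hand side is at most $Kw+\delta+n_0\eta=3\varepsilon^2/100$.

\textbf{Estimation error.}
Lift fresh observations to get paths with density $P^\star$. Apply Proposition~\ref{prop:oracle} with $\alpha:=\varepsilon^2/16$, conditionally on the centers and filters. Its cost is $(Kd/\varepsilon)^C$. By Jensen's inequality,
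\[
\E\|Q_{\widehat A}-P^\star\|_1\le\frac\varepsilon2+2\Big(\frac{6\varepsilon^2}{100}\Big)^{1/2}\le\varepsilon. \qedhere
\]
\end{proof}

\section{Final results and outlook}\label{sec:final}

\subsection{Polynomial-time learnability}

\begin{maintheorem}[Density estimation]\label{thm:density}
There is an algorithm with inputs $k\ge2$, $m\ge0$ and $\varepsilon\in(0,1)$, of cost at most
\[
\mathsf T:=\big(k(d+1)^{m+1}/\varepsilon\big)^C,
\]
which returns descriptions of a probability density $\widehat p$ and of a function $\widetilde p\ge0$ on $\R^d$ such that
\[
\sup_{\pi\in\mathcal A_{k,m}}\E\|\widehat p-p^\star\|_1\le\varepsilon,
\qquad
\sup_{\pi\in\mathcal A_{k,m}}\E\|\widetilde p-p^\star\|_1\le\varepsilon .
\]
One can sample exactly from $\widehat p$ at expected cost $\mathsf T$, and evaluate $\widetilde p$ at any point at cost $\mathsf T$. In particular, every mixture of $k$ Gaussians with identity covariance is learned at cost $(kd/\varepsilon)^C$.
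\end{maintheorem}

\begin{proof}
Take $a:=2C_1$ and $K:=\lceil k^2(d+1)^{4(a+1)m}d/\varepsilon\rceil$. Since $K\ge d/\varepsilon$, we have $K^{-a}\le(Kd/\varepsilon)^{-C_1}$. By Lemma~\ref{lem:model}, Lemma~\ref{lem:main} applies and returns $\widehat Q:=Q_{\widehat A}$.

Let $\widehat p$ be the density of $S(Y)$ for $Y\sim\widehat Q$. It is sampled by Lemma~\ref{lem:backward}. Since $S$ maps $P^\star$ to $p^\star$, we have $\|\widehat p-p^\star\|_1\le\|\widehat Q-P^\star\|_1$.

Next, draw $\omega\sim P_0$ once and for all, and set
\[
\widetilde p(x):=\gamma(x)\,\frac{\widehat Q}{P_0}\big(\Lift(x,\omega)\big).
\]
By \eqref{eq:lr}, the same formula with $P^\star$ in place of $\widehat Q$ gives $p^\star(x)$. If $x\sim\gamma$, then $\Lift(x,\omega)\sim P_0$. Hence the expectation over $\omega$ of $\|\widetilde p-p^\star\|_1$ equals $\|\widehat Q-P^\star\|_1$.
\end{proof}

\begin{corollary}[Score estimation]\label{cor:score}
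At cost $(k(d+1)^{m+1}/\varepsilon)^C$, one can compute a function $\widehat s:\R^d\to\R^d$, which can be evaluated at that cost, such that for all $\pi\in\mathcal A_{k,m}$,
\[
\E\int\|\widehat s-\nabla\log p^\star\|^2\,p^\star\le\varepsilon .
\]
\end{corollary}

The forward process \eqref{eq:forward} contracts the support of $\pi$, so it preserves $\mathcal A_{k,m}$. The corollary therefore applies at every noise level.

The radius in Proposition~\ref{prop:centers} does not depend on $d$. This gives our second main result.

\begin{maintheorem}[Clustering at the optimal separation]\label{thm:cluster}
There are an absolute constant $C_2$ and an algorithm with inputs $k\ge2$ and $w,\varepsilon\in(0,1)$, of cost $(kd/(w\varepsilon))^C$, with the following guarantee. Suppose that $\pi=\sum_{i=1}^kw_i\delta_{\mu_i}$, where $w_i\ge w$ for all $i$ and
\[
\Delta:=\min_{i\ne j}\|\mu_i-\mu_j\|\ge C_2\sqrt{\log\frac{k}{w\varepsilon}} .
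\]
Then, with probability at least $1-\varepsilon$, the algorithm returns estimates $(\widehat w_i,\widehat\mu_i)$ and the Voronoi partition $(\Omega_i)$ of $k$ explicit points such that, after relabeling, for all $i$,
\[
|\widehat w_i-w_i|\le\varepsilon,\qquad\|\widehat\mu_i-\mu_i\|\le\varepsilon,\qquad\P(\mu_i+Z\notin\Omega_i)\le\varepsilon .
\]
\end{maintheorem}

For $w,\varepsilon\ge1/\mathrm{poly}(k)$, the required separation is $O(\sqrt{\log k})$. This is the order below which \citet{rv} rule out polynomial sample size. Corollary~\ref{cor:score} and Theorem~\ref{thm:cluster} are proved in Appendix~\ref{app:consequences}.

\subsection{Perspectives}

The sample size of our algorithm is far above $kd/\varepsilon^2$, and we do not know whether this gap can be closed in polynomial time. It is also unclear whether a mixture of few Gaussians can be extracted efficiently from the fitted filters.

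The common covariance enters through Lemma~\ref{lem:split}. If the variance of a component is misspecified, its two views are correlated, and their cross-moment no longer has low rank. For spherical components this correlation has a single parameter, which suggests the following statement. We have not proved it.

\begin{conjecture}
Mixtures of $k$ Gaussians $\mathcal N(\mu_i,\sigma_i^2I)$ with unknown and unequal variances can be learned to total variation error $\varepsilon$ at cost $(kd/\varepsilon)^C$.
\end{conjecture}

\appendix

\section{Details for the proof of Theorem~\ref{thm:density}}

\subsection{Proof of Lemma~\ref{lem:model}}\label{app:model}

\begin{proof}
The first property follows from Assumption~\ref{ass} with $\tau=1$. If $m=0$, the span of the component densities gives $K=k$ and $\varrho=0$.

In general, let $q:=\lfloor2(a+1)m\rfloor+1$ and $\tau:=K^{-(a+1)/q}$, so that $\tau^{-m}\le\sqrt K$. Cover $\supp\pi$ by at most $k\sqrt K$ balls $\B(z,\tau)$. Let $\mathcal E$ be spanned by the products of $\gamma(\cdot-z)$ with polynomials of degree less than $q$, where $z$ ranges over the centers of these balls. Then
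\[
\dim\mathcal E\le k\sqrt K\,(d+1)^{q-1}\le k\sqrt K\,(d+1)^{2(a+1)m}\le K .
\]
Let $\mu=z+v$ with $\|v\|\le\tau$. We have $\gamma(x-v)/\gamma(x)=e^{\langle v,x\rangle-\|v\|^2/2}$. The Hermite component of degree $j$ of this function has squared norm $\|v\|^{2j}/j!$ in $L^2(\gamma)$. Keep the components of degree less than $q$, and bound the $L^1(\gamma)$ norm of the remainder by its $L^2(\gamma)$ norm. The $L^1$ distance from $\gamma(\cdot-\mu)$ to $\mathcal E$ is thus at most
\[
\Big(\sum_{j\ge q}\frac{\tau^{2j}}{j!}\Big)^{1/2}\le2\tau^q=2K^{-a-1}\le K^{-a}. \qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:backward}}\label{app:backward}

\begin{proof}
Let $W_t(z):=U_t(I\otimes(1,z))$, with $(1,z)$ a column vector, so that $\phi_t=W_t(y_t)\phi_{t-1}$. Start from $A_T:=A$, and define for $t=T,\dots,1$
\[
\zeta_t(z):=\tr\big(W_t(z)^\top A_tW_t(z)\big),\qquad
A_{t-1}:=\frac{W_t(y_t)^\top A_tW_t(y_t)}{\zeta_t(y_t)} .
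\]
Suppose that $A_t\succeq0$ has trace one. Then so does $U_t^\top A_tU_t$, because $U_tU_t^\top=I$. Let $G_t$ be the sum of its $k_{t-1}$ diagonal blocks of size $d+1$. Then $G_t\succeq0$, $\tr G_t=1$ and $\zeta_t(z)=(1,z)^\top G_t(1,z)$. In particular $\zeta_t>0$ almost everywhere, and $A_{t-1}\succeq0$ has trace one.

We have $\phi_t^\top A_t\phi_t=\zeta_t(y_t)\,\phi_{t-1}^\top A_{t-1}\phi_{t-1}$ and $\phi_0^\top A_0\phi_0=1$. This proves the factorization, with $q_t=\zeta_t\gamma$.

Write $\zeta_t(z)=g_0+2\langle g,z\rangle+z^\top G'z$, where $G'\succeq0$ and $g_0+\tr G'=1$. Gaussian moments give, for a unit vector $v$,
\[
\int q_t=1,\qquad\int z\,q_t(z)\dd z=2g,\qquad\int\langle v,z\rangle^2q_t(z)\dd z=1+2v^\top G'v\le3 .
\]
In particular $u_t=2\sqrt T\,g$ is explicit.

To sample from $q_t$, diagonalize $G_t$. This writes $q_t$ as a mixture of densities $(b_0+\langle b,z\rangle)^2\gamma(z)$ with $b_0^2+\|b\|^2=1$. Such a density is standard Gaussian orthogonally to $b$. Along $b$, it is $(b_0+\|b\|s)^2\gamma_1(s)\le(1+s^2)\gamma_1(s)$, where $\gamma_1$ is the one-dimensional Gaussian density. The density $\frac12(1+s^2)\gamma_1(s)$ is the even mixture of a Gaussian and of a symmetrized chi variable with three degrees of freedom. Rejection sampling from it succeeds with probability $1/2$ at each trial. Drawing $y_T,\dots,y_1$ in turn gives a sample of $Q_{U,A}$.
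\end{proof}

\subsection{Proof of Proposition~\ref{prop:drift}}\label{app:drift}

\begin{proof}
Write $Q:=Q_{U,I/k_T}=\|\phi_T\|^2P_0/k_T$.

\textbf{Domination.}
The projection of $\sqrt{\ell_\theta}$ on the features is $\langle\beta,\phi_T\rangle$ for some vector $\beta$ with $\|\beta\|\le1$. Let $H$ be the event that $|\langle\beta,\phi_T\rangle-\sqrt{\ell_\theta}|>\sqrt{\ell_\theta}/2$. Its probability under $P_\theta$ is
\[
\E_0[\ell_\theta\one_H]\le4\,\E_0\big|\langle\beta,\phi_T\rangle-\sqrt{\ell_\theta}\big|^2=4\res_U(\theta)^2\le\frac14 .
\]
Outside $H$ we have $\|\phi_T\|\ge\sqrt{\ell_\theta}/2$, and hence
\begin{equation}\label{eq:dom}
Q/P_\theta\ge1/(4K).
\end{equation}

\textbf{Cumulated Hellinger distance.}
This step is a classical argument from sequential prediction \citep[see][]{hm}. Let $g:=\gamma(\cdot-\theta/\sqrt T)$ and $h_t:=\|\sqrt{q_t}-\sqrt g\|_2$. Note that $h_t$ depends only on $y_{t+1},\dots,y_T$, and that
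\[
\int\sqrt{q_tg}=1-h_t^2/2\le e^{-h_t^2/2}.
\]
Integrating over $y_1$, then $y_2$, and so on, we get
\[
\E_\theta\Big[\sqrt{Q/P_\theta}\;e^{\frac12\sum_th_t^2}\Big]
=\int\prod_{t=1}^T\Big(\sqrt{q_t(y_t)g(y_t)}\;e^{h_t^2/2}\Big)\dd y\le1 .
\]
By Markov's inequality, the variable inside the expectation is at most $4$ with probability at least $3/4$. Together with \eqref{eq:dom}, this shows that with probability at least $1/2$,
\begin{equation}\label{eq:hell}
\sum_{t=1}^Th_t^2\le2\log4+\log(4K)=\log(64K).
\end{equation}

\textbf{Drift error.}
Let $v$ be a unit vector. Since $\|\theta\|^2\le T$, we have $\int\langle v,z\rangle^2g\le2$. By Cauchy--Schwarz and Lemma~\ref{lem:backward},
\[
\frac{\langle v,u_t-\theta\rangle^2}{T}
=\Big(\int\langle v,z\rangle(q_t-g)\Big)^2
\le2h_t^2\int\langle v,z\rangle^2(q_t+g)\le10h_t^2 .
\]
Take the supremum over $v$, sum over $t$ and use \eqref{eq:hell}. The bound on $\bar u$ follows by convexity.
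\end{proof}

\subsection{Proof of Proposition~\ref{prop:oracle}}\label{app:oracle}

\begin{proof}
Let $Y_1,\dots,Y_n$ be the paths, with $n=\lceil M^2/\alpha^4\rceil$, and let $\kappa:=\alpha^3/M^2$. Starting from $A_1:=I/M$, define
\[
\bar A_s:=(1-\alpha)A_s+\alpha\frac IM,\qquad
H_s:=\frac{F(Y_s)}{Q_{\bar A_s}(Y_s)},\qquad
A_{s+1}:=\mathrm{Proj}_\cK(A_s+\kappa H_s).
\]
The output is $\widehat A:=\frac1n\sum_{s=1}^n\bar A_s$. The projection is for the Frobenius norm. It is computed by diagonalizing the blocks and projecting the vector of all eigenvalues on the simplex.

We have $Q_{\bar A_s}\ge\alpha\tr F/M$, which is positive almost everywhere. Hence
\[
\|H_s\|_F\le\tr H_s\le\frac M\alpha,\qquad\langle H_s,A_s\rangle\le\frac1{1-\alpha}\le1+2\alpha .
\]
Fix $A\in\cK$. Since the projection is a contraction,
\[
\|A_{s+1}-A\|_F^2\le\|A_s-A\|_F^2-2\kappa\langle H_s,A-A_s\rangle+\kappa^2M^2/\alpha^2 .
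\]
Summing over $s$ and using $\|A_1-A\|_F^2\le2$ gives
\[
\frac1n\sum_{s=1}^n\langle H_s,A\rangle\le1+2\alpha+\frac1{\kappa n}+\frac{\kappa M^2}{2\alpha^2}\le1+4\alpha .
\]
The path $Y_s$ is independent of $A_s$, so $\E\langle H_s,A\rangle=\E\int PQ_A/Q_{\bar A_s}$. By convexity of $x\mapsto1/x$,
\[
\E\int\frac{PQ_A}{Q_{\widehat A}}\le1+4\alpha .
\]
Put $R:=\sqrt{PQ_A}$ and $h:=\|\sqrt P-\sqrt{Q_A}\|_2$, so that $\int R=1-h^2/2$. By Cauchy--Schwarz,
\[
\E\|R-Q_{\widehat A}\|_1^2\le\E\int\frac{(R-Q_{\widehat A})^2}{Q_{\widehat A}}
=\E\int\frac{R^2}{Q_{\widehat A}}-2\int R+1\le4\alpha+h^2 ,
\]
and also $\|R-P\|_1=\int\sqrt P\,|\sqrt{Q_A}-\sqrt P|\le h$. Therefore $\E\|Q_{\widehat A}-P\|_1\le2\sqrt\alpha+2h$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:filter}}\label{app:filter}

\begin{proof}
The parameters $T$, $D$, $V$ and $n$ are all at most $N^C$, and so is the cost. For a suitable $C$, the hypothesis $\varrho\le N^{-C}$ implies
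\begin{equation}\label{eq:rho}
\varrho^2\le\frac{\eta}{8TDV^2}.
\end{equation}
Throughout, $\theta$ stands for $(\mu-c)/\sigma$. The expectations $\E_0$ and $\E_{\theta/2}$ are over a new path, with the matrices $U_t$ held fixed. Let $\Pi_t:=U_t^\top U_t$, which is an orthogonal projection, and define the loss at step $t$ by
\[
\mathrm{loss}_t(\mu):=\big\|(I-\Pi_t)\,\E_{\theta/2}[\psi_t]\big\|^2 .
\]

\textbf{The losses add up.}
Let $v_t:=\E_{\theta/2}[\phi_t]$ and $\nu:=1+\|\theta\|^2/(4T)$. The increments are independent, so
\[
\E_{\theta/2}[\psi_t]=v_{t-1}\otimes\Big(1,\frac{\theta}{2\sqrt T}\Big),
\qquad
\|v_t\|^2=\nu\|v_{t-1}\|^2-\mathrm{loss}_t(\mu).
\]
Hence $\|v_T\|^2\ge\nu^T\big(1-\sum_t\mathrm{loss}_t(\mu)\big)$. Moreover, $x-x^2/2\le\log(1+x)\le x$ for $x\geq0$ gives
\[
1-\frac{\|\theta\|^4}{32T}\le e^{-\|\theta\|^2/4}\nu^T\le1 .
\]
By \eqref{eq:res}, for $\|\theta\|\le r$,
\begin{equation}\label{eq:sumloss}
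\res_U(\theta)^2\le\frac{r^4}{32T}+\sum_{t=1}^T\mathrm{loss}_t(\mu).
\end{equation}

\textbf{The cut-off barely affects nearby means.}
Let $\bar\chi_t(\mu):=\E_{\theta/2}[\chi_t]$. By \eqref{eq:ortho}, $\E_0\|\psi_t\|^2\le D$. For $\|\theta\|\le r$, H\"older's inequality with exponents $(2,4,4)$, Markov's inequality and \eqref{eq:lr} give
\[
\big\|\E_{\theta/2}[\psi_t]-\bar\chi_t(\mu)\big\|
\le\E_0\big[\|\psi_t\|\,\one\{\|\psi_t\|>V\}\,\ell_{\theta/2}\big]
\le D^{1/2}\Big(\frac D{V^2}\Big)^{1/4}e^{3r^2/8}.
\]
Consequently, for $\|\theta\|\le r$,
\begin{equation}\label{eq:cut}
\mathrm{loss}_t(\mu)\le\frac{2D^{3/2}e^{r^2}}{V}+2\big\|(I-\Pi_t)\bar\chi_t(\mu)\big\|^2 .
\end{equation}

\textbf{The cut-off preserves the rank.}
Condition on $U_1,\dots,U_{t-1}$. The two paths of Lemma~\ref{lem:split} are independent and identically distributed given $\mu$. So the matrix \eqref{eq:gammahat} has mean
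\[
\Gamma_t:=\int\bar\chi_t(\mu)\bar\chi_t(\mu)^\top\pi(\dd\mu)\succeq0 ,
\]
where the integral runs over all latent means, near or far. It is an average of $n$ independent matrices of Frobenius norm at most $V^2$. Thus
\[
\E\|\widehat\Gamma_t-\Gamma_t\|_F\le V^2/\sqrt n .
\]
If $k_t=(d+1)k_{t-1}$, then $\Pi_t=I$ and \eqref{eq:pca} below is trivial. Suppose instead that $k_t=K<(d+1)k_{t-1}$.

The path $Y^+$ is generated from $X$ by a random mechanism which does not depend on $\mu$. Therefore
\[
\bar\chi_t(\mu)=\int\xi(x)\,\gamma(x-\mu)\,\dd x,
\qquad\text{where }\xi(x):=\E[\chi_t(Y^+)\mid X=x]\text{ satisfies }\|\xi(x)\|\le V .
\]
By the second of Properties $\PK$, for every $\mu\in\supp\pi$ the vector $\bar\chi_t(\mu)$ is within $V\varrho$ of the space $\{\int\xi f:f\in\mathcal E\}$, which has dimension at most $K$. The Courant--Fischer formula yields $\lambda_{K+1}(\Gamma_t)\le V^2\varrho^2$.

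Let $x$ be a unit vector in the range of $I-\Pi_t$. By the choice of $U_t$ and Weyl's inequality,
\[
x^\top\Gamma_tx\le\lambda_{K+1}(\widehat\Gamma_t)+\|\widehat\Gamma_t-\Gamma_t\|_F\le V^2\varrho^2+2\|\widehat\Gamma_t-\Gamma_t\|_F .
\]
Summing over an orthonormal basis of that range, which has at most $D$ elements, we obtain
\begin{equation}\label{eq:pca}
\E\int\big\|(I-\Pi_t)\bar\chi_t(\mu)\big\|^2\pi(\dd\mu)=\E\tr\big((I-\Pi_t)\Gamma_t\big)\le DV^2\Big(\varrho^2+\frac2{\sqrt n}\Big).
\end{equation}

\textbf{Conclusion.}
By \eqref{eq:sumloss}, \eqref{eq:cut} and \eqref{eq:pca}, the expectation in the statement is at most
\[
\frac{r^4}{32T}+\frac{2TD^{3/2}e^{r^2}}V+2TDV^2\varrho^2+\frac{4TDV^2}{\sqrt n}.
\]
By $T\ge r^4/\eta$, \eqref{eq:params} and \eqref{eq:rho}, each of the four terms is at most $\eta/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:centers}}\label{app:centers}

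We first record that nearest-point selection has a dimension-free error.

\begin{lemma}[Nearest point]\label{lem:nearest}
Let $X=\mu+Z$ with $\mu$ fixed, and let $s>0$. If $\|c-\mu\|\ge\|c'-\mu\|+s$, then
\[
\P(\|X-c\|\le\|X-c'\|)\le e^{-s^2/8}.
\]
Hence, if $\mathcal D$ is a fixed finite set, then with probability at least $1-|\mathcal D|e^{-s^2/8}$ every nearest point to $X$ in $\mathcal D$ is within $\mathrm{dist}(\mu,\mathcal D)+s$ of $\mu$.
\end{lemma}

\begin{proof}
On the event considered,
\[
2\langle Z,c-c'\rangle\ge\|c-\mu\|^2-\|c'-\mu\|^2\ge s\big(\|c-\mu\|+\|c'-\mu\|\big)\ge s\|c-c'\| .
\]
The Gaussian tail bound gives the first claim. The second follows by a union bound, with $c'$ a nearest point to $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:centers}]
We have $2^J\le2d$ and $e^{r^2}=(64K/(w\delta))^{225}$. So every call to Proposition~\ref{prop:filter} costs at most $N^C$, and its condition on $\varrho$ holds. The total cost is $N^C$.

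Call a cell \emph{heavy} if its mass is at least $w$. Let $\mathcal I_j$ be the event that every heavy cell is contained in $\B(c,r2^j)$ for some $c\in\cC_j$. We must show that $\P(\mathcal I_0)\ge1-\delta$. We shall use repeatedly that $L\ge4$ and
\begin{equation}\label{eq:miss}
K(1-w/4)^{n_j}\le Ke^{-L-j}\le\frac{\delta}{64}e^{-j}.
\end{equation}

\textbf{Initialization.}
Let $E$ be a heavy cell. With probability at least $w/2$, an observation has $\mu\in E$ and $\|Z\|\le\sqrt{2d}$. In that case $E\subset\B(X,\sqrt{2d}+2)\subset\B(X,r2^J)$. By \eqref{eq:miss}, $\mathcal I_J$ fails with probability at most $\delta/64$.

We now fix $j\ge1$ and condition on a value of $\cC_j$ for which $\mathcal I_j$ holds. Put $\sigma=2^j$.

\textbf{Fit.}
By Proposition~\ref{prop:filter} and Markov's inequality, except with probability $32n_j\eta_j/w=\delta2^{-j-1}$,
\[
\sum_{c\in\cC_j}\int_{\B(c,r\sigma)}\res_{U^c}\Big(\frac{\mu-c}\sigma\Big)^2\pi(\dd\mu)\le\frac w{32}.
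\]
Condition on filters for which this holds. Let $E$ be a heavy cell, and take $c\in\cC_j$ with $E\subset\B(c,r\sigma)$. The points $\mu\in E$ with $\res_{U^c}((\mu-c)/\sigma)>1/4$ have mass at most $w/2$. The other points of $E$ therefore have mass at least $w/2$.

\textbf{Denoise.}
Suppose that the latent mean of a fresh observation is one of these other points. Its lifted path has density $P_\theta$, with $\theta=(\mu-c)/\sigma$ and $\|\theta\|^2\le r^2\le T$. By Proposition~\ref{prop:drift}, with probability at least $1/2$,
\[
\|c+\sigma\bar u-\mu\|=\sigma\|\bar u-\theta\|\le\sigma\sqrt{10L}.
\]
Each fresh observation thus gives, with probability at least $w/4$, a candidate within $\sigma\sqrt{10L}+2$ of every point of $E$. By \eqref{eq:miss}, all heavy cells have such a candidate in $\mathcal D_j$, except with probability $\delta e^{-j}/64$.

\textbf{Prune.}
Condition on such a set $\mathcal D_j$, and let $s:=\sqrt{8\log(2|\mathcal D_j|)}$. By Lemma~\ref{lem:nearest}, with probability at least $w/2$, a fresh observation has $\mu\in E$ and selects a point $\widehat c$ within $\sigma\sqrt{10L}+2+s$ of $\mu$. In that case
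\[
E\subset\B\big(\widehat c,\ \sigma\sqrt{10L}+4+s\big).
\]
We have $n_j\le5(L+j)/w\le\frac5{64}e^{2L+j}$, so $2|\mathcal D_j|\le2n_j^2\le e^{4L+2j}$. Using $L\ge4$ and $\sqrt j\le2^{j-1}$,
\[
s\le\sqrt{32L+16j}\le6\sqrt{Lj}\le3\sigma\sqrt L,\qquad4\le\sigma\sqrt L .
\]
The radius above is therefore at most $(\sqrt{10}+4)\,\sigma\sqrt L\le r\sigma/2$. By \eqref{eq:miss} at level $j-1$, the event $\mathcal I_{j-1}$ holds except with probability $\delta e^{-j+1}/64$.

Adding all the failure probabilities,
\[
1-\P(\mathcal I_0)\le\frac\delta{64}+\sum_{j\ge1}\Big(\delta2^{-j-1}+\frac\delta{64}\big(e^{-j}+e^{-j+1}\big)\Big)\le\delta. \qedhere
\]
\end{proof}

\section{Proofs of Corollary~\ref{cor:score} and Theorem~\ref{thm:cluster}}\label{app:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:score}]
Let $b:=\sqrt{42d/\varepsilon}$ and $h:=b^{-3}$. Theorem~\ref{thm:density} gives $\widetilde p$ such that $\eta:=\|\widetilde p-p^\star\|_1$ satisfies $\E\eta\le b^{-6}$. Write $[x]$ for the projection of a real number $x$ on $[-b,b]$. With $e_j$ the $j$-th coordinate vector, set
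\[
g_j:=\frac{\widetilde p(\cdot+he_j)-\widetilde p}{h},\qquad\widehat s_j:=[g_j/\widetilde p],
\]
and $\widehat s_j:=0$ where $\widetilde p=0$. Since $\|\partial_j^2p^\star\|_1\le\E|Z_j^2-1|\le2$, we have $\|g_j-\partial_jp^\star\|_1\le2\eta/h+h$.

Let $s_j:=\partial_j\log p^\star$. Then $s_j(X)=-\E[Z_j\mid X]$, so $\int s_j^4p^\star\le3$. It follows that
\[
\int|s_j-[s_j]|\,p^\star\le3b^{-3},\qquad\int|s_j-[s_j]|^2p^\star\le3b^{-2}.
\]
The projection is $1$-Lipschitz, so pointwise
\[
\widetilde p\,|\widehat s_j-[s_j]|\le\big|g_j-\widetilde p\,[s_j]\big|
\le|g_j-\partial_jp^\star|+p^\star|s_j-[s_j]|+b\,|p^\star-\widetilde p| .
\]
Using also $|\widehat s_j-[s_j]|\le2b$ to replace $\widetilde p$ by $p^\star$ on the left, we get
\[
\E\int|\widehat s_j-[s_j]|\,p^\star\le\E\big[3b\eta+2\eta/h\big]+h+3b^{-3}\le9b^{-3}.
\]
Hence $\E\int|\widehat s_j-s_j|^2p^\star\le2\cdot2b\cdot9b^{-3}+2\cdot3b^{-2}=\varepsilon/d$. Sum over $j$.
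\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
\textbf{One center per component.}
Apply Proposition~\ref{prop:centers} with $K=k$, $\varrho=0$ and $\delta=\varepsilon/4$. Except with probability $\varepsilon/4$, every $\mu_i$ is within $r$ of $\cC$. Draw $n':=\lceil w^{-1}\log(4k/\varepsilon)\rceil$ fresh observations, and for each of them keep a nearest point of $\cC$. Put
\[
\rho:=r+\sqrt{8\log(4n'|\cC|/\varepsilon)}\le C\sqrt{\log(k/(w\varepsilon))}.
\]
Every component is drawn at least once, except with probability $\varepsilon/4$. By Lemma~\ref{lem:nearest}, every kept point is within $\rho$ of the latent mean of the observation that selected it, except with probability $\varepsilon/4$.

If $C_2$ is large enough, then $\Delta>4\rho$. Two kept points are then within $2\rho$ of each other if and only if they come from the same component. Choosing one point in each class gives $c_1,\dots,c_k$ with $\|c_i-\mu_i\|\le\rho$. Let $(\Omega_i)$ be their Voronoi partition. From now on we condition on these points.

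\textbf{Classification.}
For $j\ne i$, let $\Delta_{ij}:=\|\mu_i-\mu_j\|$. Since $\|c_i-\mu_j\|-\|c_j-\mu_j\|\ge\Delta_{ij}-2\rho\ge\Delta_{ij}/2$, Lemma~\ref{lem:nearest} gives
\[
\P(\mu_j+Z\in\Omega_i)\le e^{-\Delta_{ij}^2/32}.
\]
Hence both $\P(\mu_i+Z\notin\Omega_i)$ and $|\P(X\in\Omega_i)-w_i|$ are at most $ke^{-\Delta^2/32}$.

\textbf{Parameters.}
For any event $H$, testing against unit vectors shows that $\|\E[Z\one_H]\|\le\sqrt{\P(H)}$. As $\E Z=0$, we deduce that
\begin{align*}
\big\|\E[(X-\mu_i)\one\{X\in\Omega_i\}]\big\|
&\le\sqrt k\,e^{-\Delta^2/64}+\max_{j\ne i}\Big(\Delta_{ij}e^{-\Delta_{ij}^2/32}+e^{-\Delta_{ij}^2/64}\Big)\le C\sqrt k\,e^{-\Delta^2/64},\\
\E\big[\|X-\mu_i\|^2\one\{X\in\Omega_i\}\big]
&\le2d+2\max_{j\ne i}\Delta_{ij}^2e^{-\Delta_{ij}^2/32}\le2d+24 .
\end{align*}
For $C_2$ large enough, both $ke^{-\Delta^2/32}$ and $C\sqrt k\,e^{-\Delta^2/64}$ are at most $w\varepsilon/8$.

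Draw $\lceil Ckd/(w^2\varepsilon^3)\rceil$ fresh observations. Let $\widehat w_i$ be the proportion of them in $\Omega_i$, and $\widehat\mu_i$ the average of those in $\Omega_i$. Then $\widehat w_i(\widehat\mu_i-\mu_i)$ is the empirical mean of $(X-\mu_i)\one\{X\in\Omega_i\}$. By Chebyshev's inequality and a union bound, except with probability $\varepsilon/4$, we have for all $i$
\[
|\widehat w_i-w_i|\le w\varepsilon/4,\qquad\widehat w_i\|\widehat\mu_i-\mu_i\|\le w\varepsilon/4 .
\]
Then $\widehat w_i\ge3w/4$, so $\|\widehat\mu_i-\mu_i\|\le\varepsilon$. The four failure probabilities add up to $\varepsilon$.
\end{proof}

\end{document}
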